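\documentclass{article}
\usepackage{amsmath,amssymb,mathrsfs}
\newcommand{\Sp}{{\mathbf{S}}}
\newcommand{\RR}{{\mathbf{R}}}
\newcommand{\bfn}{{\mathbf{n}}}
\newcommand{\bfp}{{\mathbf{p}}}
\newcommand{\Ca}{{\rm Ca}}
\newcommand{\id}{{\rm id}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Stationary states of a very viscous drop in shear flow at every capillary number, and their stability modulo translations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 1934 G. I. Taylor predicted that a sufficiently viscous drop in a shear flow has a steady shape however strong the shear is. We prove this for the two-phase Stokes free boundary problem in two and three dimensions: if the viscosity ratio $\lambda$ exceeds a fixed constant, a smooth stationary drop exists for every capillary number $\Ca\in(0,\infty]$, and it obeys the Taylor--Cox formula with an error uniform in $\Ca$. Since ellipticity is lost as $\Ca\to\infty$, the proof uses a reversing symmetry and the Nash--Moser theorem. We then show that the drop is exponentially stable modulo translations, for every finite $\Ca$ in two dimensions and for $\Ca\leqslant c\lambda$ in three dimensions.
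\end{abstract}

\section{Introduction}

The principle of linearized stability says that an equilibrium of a parabolic equation attracts all nearby solutions if the linearization has negative spectral bound; see Chapter 9 of \cite{Lun}. Free boundary problems seldom meet this hypothesis, because their symmetries move equilibria. Cui \cite{Cui} dealt with this by viewing the problem as an equation on a manifold of domains and asking for a spectral gap only across the orbits of the symmetry group; see also \cite{PSZ}. In the same paper he used the Nash--Moser theorem to control an interface for which the ordinary implicit function theorem loses derivatives. In this way he proved the stability of a necrotic tumor.

Here we bring these two ideas to a classical problem of fluid mechanics. A drop $\Omega(t)\subseteq\RR^d$, $d=2$ or $3$, of viscosity $\lambda$ is immersed in a fluid of viscosity $1$ which moves linearly at infinity:
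\begin{equation}\tag{1.1}
\left\{\begin{array}{ll}
{\rm div}\,T=0,\quad {\rm div}\,u=0 &\mbox{in }\RR^d\setminus\partial\Omega(t),\\
{[u]}=0,\quad [T]\bfn=\sigma\kappa\bfn &\mbox{on }\partial\Omega(t),\\
u-Ax\to0&\mbox{as }|x|\to\infty,\\
V_n=u\cdot\bfn&\mbox{on }\partial\Omega(t).
\end{array}\right.
\end{equation}
The stress is $T=\mu(\nabla u+\nabla u^T)-pI$, with $\mu=\lambda$ inside and $\mu=1$ outside. Brackets denote the outer value minus the inner one, $\bfn$ is the outward normal, $\kappa$ is the sum of the principal curvatures, and $V_n$ is the normal velocity. The drop has the volume of the unit ball $B$, and $\Ca=1/\sigma$ is the capillary number. We take
$$
A=W+E,\qquad Wx=\tfrac12(x_2,-x_1,0),\qquad Ex=\tfrac{\alpha}{2}(x_2,x_1,0),
$$
omitting the last coordinate if $d=2$. The number $\alpha>0$ is fixed throughout, and constants may depend on it. Simple shear is the case $\alpha=1$.

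Usually a drop has a steady shape only below a critical capillary number, and breaks above it. Taylor \cite{Tay} found that very viscous drops in simple shear are an exception. He argued formally that their deformation saturates at $5/(4\lambda)$, so that there is no critical value at all. Experiments place the onset of this regime at $\lambda$ between $3$ and $4$ \cite{Gra}, and show it also in other planar flows with vorticity \cite{BL}. Cox \cite{Cox} and Rallison \cite{Ral1} developed the formal expansion. The surveys \cite{Ral2,Sto} describe the subject.

Exact solutions are known in limiting cases: ellipses and ellipsoids when $\sigma=0$ \cite{Ros,BK}, and plane bubbles when $\lambda=0$ \cite{Ric}. There are theorems on drops relaxing to rest \cite{GP,FR,PS}, on steadily falling drops \cite{EKS}, and on bubbles in porous media \cite{GGHPS}. To our knowledge, Taylor's prediction has not been proved in either dimension.

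Our first goal is to prove it. We show that there is $\lambda_0$ such that for all $\lambda\geqslant\lambda_0$ and \emph{all} $\sigma\geqslant0$ the problem (1.1) has a smooth stationary solution $\{r<1+h(\theta)\}$. For $d=3$ it satisfies
$$
h=\frac{5\alpha}{4\lambda}\cdot\frac{\theta_1^2-\theta_2^2+2\tau\theta_1\theta_2}{1+\tau^2}+O(\lambda^{-2}),\qquad \tau=\frac{20}{19\lambda\Ca},
$$
uniformly in $\Ca$. This is the formula of Taylor and Cox. The precise statement is Theorem 4.2.

Our second goal is stability. If $\Omega(t)$ solves (1.1), so does $\Omega(t)+e^{tA}z$ for every $z\in\RR^d$, so stability can hold only modulo translations. We prove nonlinear exponential stability in this sense for all $\sigma>0$ if $d=2$, and for $\Ca\leqslant c\lambda$ if $d=3$; see Theorem 5.4. We do not decide stability for $d=3$ and $\Ca>c\lambda$, and we do not compute $\lambda_0$.

The difficulty is the following. To leading order the shape is rotated by $W$ and damped by a first order elliptic operator with coefficient $\sigma/\lambda$. The strain adds a first order term of size $1/\lambda$, which dominates the damping when $\Ca$ is large. Moreover, the rotation does not act on axisymmetric shapes, so these are determined by the vanishing damping alone. What saves the argument is that the reflection $x_2\mapsto-x_2$ reverses the imposed flow but preserves the capillary one. This closes the streamlines on symmetric surfaces and lets us divide half of the equations by $\sigma/\lambda$. The resulting system is invertible down to $\sigma=0$, with a loss of derivatives.

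Two further tools are borrowed. The use of invariance to obtain higher order estimates goes back to \cite{GP,EP}, and Lemma 3.1 is a version on the sphere of the reversible center theorem \cite{Dev}.

Section 2 reduces (1.1) modulo translations to an equation on the sphere. Section 3 contains two lemmas on reversible perturbations of a rotation. Stationary drops are constructed in Section 4, and their stability is studied in Section 5.

\section{The equation on the space of nearly spherical drops}

\subsection{Basic concepts}

Let $\Sp=\partial B$, and let $H^s=H^s(\Sp)$ carry the norm $\|f\|_s=\|(1-\Delta)^{s/2}f\|_{L^2}$. We fix $k=7/2$ and set
$$
\eps=1/\lambda,\qquad\delta=\sigma/\lambda,\qquad Z=W\theta\cdot\nabla=-\tfrac12\partial_\varphi,
$$
where $\varphi$ is the azimuth. Let $J$ be the reflection $x_2\mapsto-x_2$, so that $JAJ=-A$. We write $Jf=f\circ J$ and $f_\pm=(f\pm Jf)/2$. The words even and odd, and the subscripts in $C^\infty_\pm$ and $H^s_\pm$, refer to $J$.

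Let $\Pi_l$ be the projection onto spherical harmonics of degree $l$, and $\Pi_*=\Pi_0+\Pi_1$. Let $D=\sum\nu_l\Pi_l$, where
$$
\nu_0=\nu_1=1,\qquad \nu_l=\frac{l(l+d-1)(2l+d-2)}{2(l^2+(l+d)(l+d-2))}\quad(l\geqslant2).
$$
Thus $\nu_l$ is comparable to $1+l$. We have $\nu_2=20/19$ for $d=3$ and $\nu_2=1$ for $d=2$. Put $\beta(\eps)=5\eps/(2+3\eps)$ for $d=3$, and $\beta(\eps)=2\eps/(1+\eps)$ for $d=2$.

We describe surfaces by embeddings $X:\Sp\to\RR^d$ close to the identity.

\medskip\noindent{\bf Lemma 2.1}\ \ {\em There are analytic maps $U_E:H^s\times\RR\to H^s$ $(s=k,k+1)$ and $U_1:H^{k+1}\times\RR\to H^k$, defined near $(X,\eps)=(\id,0)$, with the following properties.

$(1)$ For $\eps>0$ and $\partial\Omega=X(\Sp)$, the velocity in $(1.1)$ satisfies $u\circ X=WX+U_E+\delta U_1$. The map $U_E$ is linear in $E$, which may be any symmetric trace-free matrix.

$(2)$ $U_E(X,0)$ is a rigid motion composed with $X$.

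$(3)$ $U_E(\id,\eps)=\beta(\eps)E\theta$ and $U_1(\id,\eps)=0$. The derivative of $h\mapsto\theta\cdot U_1((1+h)\theta,0)$ at $0$ is $-D(I-\Pi_*)h$ plus a harmonic of degree one.}

\medskip\noindent{\em Proof.} Write $u=\varrho+\eps w$ inside, with $\varrho$ a rigid motion, and $u=Ax+v$ outside. Then $(w,p)$ and $(v,q)$ solve the Stokes system with viscosity $1$. With $T_1$ the corresponding stress, the interface conditions are
\begin{equation}\tag{2.1}
v-\varrho-\eps w=-Ax,\qquad T_1(w,p)\bfn-T_1(v,q)\bfn=2E\bfn-\sigma\kappa\bfn .
\end{equation}
Extend $X-\id$ by a bounded linear operator to an $H^{s+1/2}(\RR^d)$ function supported in $2B$. This gives a diffeomorphism $\Theta$, by which we pull the problem back to $B$ and its complement. We require $w\circ\Theta$ to be orthogonal in $L^2(B)$ to the rigid motions.

Take velocities in $H^{s+1/2}$ and pressures in $H^{s-1/2}$, on $B$ and on $3B\setminus\overline B$. The exterior pair is to solve the homogeneous Stokes system outside $2\overline B$ and to decay. The data are forces in $H^{s-3/2}$ and divergences in $H^{s-1/2}$, supported in $2\overline B$, a velocity jump in $H^s(\Sp)$ and a traction in $H^{s-1}(\Sp)$. Since $H^{s-1/2}(\RR^d)$ is an algebra, the operator sending unknowns to data is analytic in $(X,\eps)$.

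At $(\id,0)$ this operator is an isomorphism. Indeed, let $d=3$. For each $\varrho$ the exterior Dirichlet problem has a unique solution \cite[Chapter V]{Gal}. The interior traction problem is then uniquely solvable if and only if the total force and torque vanish \cite[Chapter IV]{BF}. These conditions determine $\varrho$, because the resistance matrix of a sphere is invertible.

For $d=2$ we allow $v$ to be a Stokeslet of unknown strength plus a decaying field. The balance of force determines this strength, the balance of torque determines the rotation in $\varrho$, and the decay determines the translation. For the data in (2.1) the strength is zero, since $E\bfn$ and $\kappa\bfn$ have zero resultant.

Hence the solution is analytic in $(X,\eps)$ and linear in the data. The matrix $W$ contributes $u=Wx$, and $E$ contributes a boundary velocity $\varrho+\eps w$, which we call $U_E$. This proves (2).

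For the capillary part take $s=k$ and $X\in H^{k+1}$, so that the traction is in $H^{k-1}$. The field $\kappa\bfn$ exerts no total force or torque. Thus at $\eps=0$ this part has $\varrho=0$ and $v=0$. Its boundary velocity is therefore of the form $\sigma\eps U_1$ with $U_1$ analytic, which proves (1).

The first formula in (3) is the classical solution for a spherical inclusion \cite{Esh,Cox}, and the second is clear. At $\eps=0$ the field $U_1$ equals $w$ up to a rigid motion. If $h$ is the restriction of a solid harmonic $H$ of degree $l\geqslant2$, the linearized interior traction is $-(l-1)(l+d-1)h\theta$. Solving with a combination of $\nabla H$ and $|x|^2\nabla H-\frac{2l}{l+d}xH$ gives the normal velocity $-\nu_lh$. For $l\leqslant1$ the linearized traction vanishes. $\quad\Box$

\medskip
For $\eps>0$ the velocity depends only on the surface $X(\Sp)$. Hence $U_E$ and $U_1$ commute with reparametrizations, transform naturally under $O(d)$ when $E$ is transformed too, and have zero flux through the surface. These identities extend to $\eps\leqslant0$ by analyticity.

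\subsection{Reduction modulo translations}

For small $\rho$ define $h$ by $(1+h)^d=1+d\rho$, and put $X_\rho=(1+h)\theta$ and $\Omega_\rho=\{r<1+h(\theta)\}$. Then $|\Omega_\rho|=|B|$ if and only if $\Pi_0\rho=0$. A boundary velocity $U$ changes $\rho$ at the rate
$$
N(\rho)U=(1+h)^{d-1}U\cdot\theta-(1+h)^{-1}U\cdot\nabla\rho ,
$$
and $\int_\Sp N(\rho)U$ is the flux of $U$.

Evaluate $U_E$ and $U_1$ at $X_\rho$. The map $c\mapsto\Pi_1N(\rho)c$ is invertible on constant vectors. So there are unique vectors $c_E$, $c_1$, analytic in $(\rho,\eps)$, with $\Pi_1N(\rho)(U_E-c_E)=\Pi_1N(\rho)(U_1-c_1)=0$. Define
$$
P=-Z\rho+N(\rho)(U_E-c_E),\qquad Q=N(\rho)(U_1-c_1)-\Pi_*\rho,\qquad F=P+\delta Q .
$$
These maps are analytic from a neighborhood of $0$ in $H^{k+1}\times\RR$ to $H^k$, and
\begin{equation}\tag{2.2}
\Pi_*F(\rho)=-(Z+\delta)\Pi_*\rho .
\end{equation}
The flow around $z+\Omega$ is $u(x-z)+Az$. Hence, if $\Pi_*\rho=0$, the domains $z(t)+\Omega_{\rho(t)}$ solve (1.1) exactly when
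\begin{equation}\tag{2.3}
\rho'=F(\rho),\qquad z'=Az+c_E+\delta c_1 .
\end{equation}
The condition $\Pi_1\rho=0$ defines a slice transversal to the translations. Indeed, the derivative of $\Pi_1\rho$ along them is the invertible map $\Pi_1N(\rho)$. So every nearly spherical drop of volume $|B|$ is $z+\Omega_\rho$ for a unique small $\rho$ with $\Pi_*\rho=0$, and $(z,\rho)$ depends continuously on the drop. The last term of $Q$ vanishes on the slice; it only serves to make $D$ invertible.

From now on a prime on a map denotes its derivative in $\rho$.

\medskip\noindent{\bf Lemma 2.2}\ \ {\em $(1)$ We have $P=a-b\cdot\nabla\rho$, where the function $a$ and the tangent field $b$ are analytic in $(\rho,\eps)$ from $H^s\times\RR$ to $H^s$, $s=k,k+1$. Hence $P'=-b\cdot\nabla+K$, where $K$ is analytic from $H^{k+2}\times\RR$ to $L(H^k)\cap L(H^{k+1})$.

$(2)$ $P(0,\eps)=\beta(\eps)\theta\cdot E\theta$ and $Q(0,\eps)=0$. At $(\rho,\eps)=(0,0)$ we have $b=W\theta$, $K=0$ and $Q'=-D$.

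$(3)$ If $\Pi_*\rho=0$, then $P(\rho,0)=-Z\rho-\Sigma(\rho)\theta\cdot\nabla\rho$, where $\Sigma(\rho)$ is a skew matrix, analytic in $\rho$ and linear in $E$, and $\Sigma(0)=0$.

$(4)$ $P(J\rho)=-JP(\rho)$ and $Q(J\rho)=JQ(\rho)$. If $\rho$ is even, then $b(J\theta)=-Jb(\theta)$ and $KJ=-JK$. Also $F$ commutes with $\theta\mapsto-\theta$, and $c_E,c_1$ change sign under this map.}

\medskip\noindent{\em Proof.} Take $a=(1+h)^{d-1}(U_E-c_E)\cdot\theta$, and let $b$ be $W\theta$ plus the tangential part of $(1+h)^{-1}(U_E-c_E)$. Then $Kf=a'f-(b'f)\cdot\nabla\rho$, which gives (1).

At $\eps=0$ we have $U_E-c_E=\Sigma(\rho)X_\rho+t(\rho)$ with $\Sigma$ skew, $t$ a constant vector and $\Sigma(0)=0$. The definition of $c_E$ gives $\Pi_1N(\rho)t=\Sigma\theta\cdot\nabla\Pi_1\rho$. So $t$ vanishes to second order at $\rho=0$, and $t=0$ if $\Pi_1\rho=0$. Since $a=(1+h)^{d-1}t\cdot\theta$, this proves (3) and $K(0,0)=0$. The rest of (2) follows from Lemma 2.1. Assertion (4) follows from the $O(d)$ covariance and $JAJ=-A$. $\quad\Box$

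\subsection{The action of diffeomorphisms}

For a diffeomorphism $\Phi$ of $\Sp$ close to the identity, put $P^\Phi(\rho)=P(\rho\circ\Phi^{-1})\circ\Phi$. Define $Q^\Phi$, $F^\Phi$ and the operator $K^\Phi(\rho)$ by the same conjugation.

These objects can be written without $\Phi^{-1}$. Namely, evaluate $U_E,U_1$ at the embedding $(1+h)\Phi$, replace $\theta$ by $\Phi$ and $\nabla$ by $(d\Phi)^{-T}\nabla$, and insert the Jacobian of $\Phi$ in the integrals defining $\Pi_0,\Pi_1$. Hence they are jointly analytic in $(\Phi,\rho,\eps)$, in the spaces above, when $\Phi\in H^{r}$ with $r=k+3$. Here we regard $\Phi$ as an $\RR^d$-valued function and replace it by $\Phi/|\Phi|$.

Let $\bfp$ denote a tuple of functions on $\Sp$, the first of which is $\Phi$, and of real parameters. For a rotation $O$, let $\bfp_O$ be obtained by composing all the functions with $O$. Call a function $G(\bfp)$ \emph{equivariant} if $G(\bfp_O)=G(\bfp)\circ O$ for $O$ near $I$. Call an operator $G(\bfp)$ equivariant if $G(\bfp_O)(f\circ O)=(G(\bfp)f)\circ O$. The maps just defined and their derivatives in $\rho$ are equivariant.

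Let $Y^\gamma$ be a product of $|\gamma|$ infinitesimal rotations, acting on operators by iterated commutators.

\medskip\noindent{\bf Lemma 2.3}\ \ {\em Let $G$ be equivariant and analytic in an $H^r$-neighborhood of a smooth point, with values in one of the above spaces of functions or operators. For smooth $\bfp$ in a fixed smaller neighborhood,
\begin{equation}\tag{2.4}
\|Y^\gamma G(\bfp)\|\leqslant C_\gamma(1+\|\bfp\|_{r+|\gamma|}).
\end{equation}
In particular $P$, $Q$ and $b$ are smooth tame maps near $0$ in $C^\infty(\Sp)\times\RR$, in the sense of Hamilton {\rm\cite{Ham}}.}

\medskip\noindent{\em Proof.} Differentiating $G(\bfp_O)$ at $O=I$ shows that $Y^\gamma G(\bfp)$ is a sum of terms $G^{(j)}(\bfp)[Y^{\gamma_1}\bfp,\ldots,Y^{\gamma_j}\bfp]$ with $\sum|\gamma_i|=|\gamma|$. By Cauchy's estimates each $G^{(j)}$ is bounded on a fixed smaller ball. By interpolation, $\prod\|\bfp\|_{r+|\gamma_i|}\leqslant C\|\bfp\|_r^{j-1}\|\bfp\|_{r+|\gamma|}$. This gives (2.4), and also the continuity of $Y^\gamma G$.

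The norm $\|f\|_{k+n}$ is equivalent to $\sum_{|\gamma|\leqslant n}\|Y^\gamma f\|_k$. So the last assertion follows by applying (2.4), at $\Phi=\id$, to $P^\Phi$, $Q^\Phi$, $b(\rho\circ\Phi^{-1})\circ\Phi$ and their derivatives, with the increments included in $\bfp$. $\quad\Box$

\section{Reversible perturbations of a rotation}

We first show that a reversible vector field near $Z$ is a differential rotation in suitable coordinates.

\medskip\noindent{\bf Lemma 3.1}\ \ {\em Let $b$ be a smooth tangent field on $\Sp$, close to $W\theta$ in $C^3$, with $b(J\theta)=-Jb(\theta)$. There are a diffeomorphism $\Phi$ commuting with $J$ and a smooth function $\omega>0$ with $Z\omega=0$ such that
$$
(b\cdot\nabla f)\circ\Phi=\omega Z(f\circ\Phi)\qquad\mbox{for all }f.
$$
The map $b\mapsto(\Phi,\omega)$ is continuous and tame, and sends $W\theta$ to $(\id,1)$.}

\medskip\noindent{\em Proof.} Extend $b$ to $\RR^d$ as $Wx+\tilde b(x)$, where $\tilde b$ is the $1$-homogeneous extension of $b-W\theta$ times a radial cutoff equal to $1$ near $\Sp$. The extension is reversible and tangent to all spheres centered at $0$.

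For $|x|\leqslant2$ and $\omega$ near $1$, we look for a vector $m$ and a $4\pi$-periodic function $v$ of mean zero such that $\gamma(t)=e^{tW}(x+v(t))$ solves
$$
\omega\gamma'=b(\gamma)-e^{tW}m .
$$
This equation reads
$$
\omega v'=(1-\omega)W(x+v)+e^{-tW}\tilde b\big(e^{tW}(x+v)\big)-m .
$$
Its mean determines $m$. Integrating the remainder gives a contraction for $v$ in $C^0$. So there is a unique small solution $v(t;x,\omega)$, $m(x,\omega)$, and it is smooth. When we differentiate in $(x,\omega)$, the highest derivative of $v$ always appears with the same small coefficient. By interpolation, the $C^j$ norms of $v$ and $m-(1-\omega)Wx$ are therefore at most $C_j\|\tilde b\|_{C^j}$.

Uniqueness, applied to $\gamma(t+s)$ and $J\gamma(-t)$, gives
$$
v(t;e^{sW}x)=e^{sW}v(t+s;x),\qquad m(e^{sW}x)=e^{sW}m(x),
$$
$$
v(t;Jx)=Jv(-t;x),\qquad m(Jx)=-Jm(x).
$$
On the plane $x_2=0$ the last identity makes $m$ parallel to $e_2$. By rotation, $m(x)$ is parallel to $Wx$ wherever $Wx\neq0$. In particular $m_2=0$ where $x_1=0$, and
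$$
m=g(x,\omega)Wx,\qquad g=-2\int_0^1(\partial_1m_2)(sx_1,x_2,\ldots,x_d,\omega)\,ds .
$$
The function $g$ is smooth, also on the axis of rotation. It is invariant under $e^{sW}$, and is $C^1$-close to $1-\omega$. Thus $g=0$ defines a smooth invariant function $\omega(x)$.

Put $\Psi(x)=x+v(0;x,\omega(x))$. Then $\Psi(e^{tW}x)=\gamma(t)$, so $\omega\,d\Psi(Wx)=b(\Psi)$. Also $\Psi J=J\Psi$, and $|\Psi|$ is constant along $e^{tW}x$. Since $b$ is homogeneous near $\Sp$, the map $\Phi=\Psi/|\Psi|$ on $\Sp$ satisfies the same identity. It is $C^1$-close to the identity, hence a diffeomorphism. The remaining steps were a differentiation, a scalar implicit function and compositions, all of which are continuous and tame. $\quad\Box$

\medskip
The next lemma inverts the linear system that will arise in Section 4, uniformly in $\delta$.

\medskip\noindent{\bf Lemma 3.2}\ \ {\em There is $\eta>0$ with the following property. Let $|\delta|\leqslant1$. Let $K\in L(H^k)\cap L(H^{k+1})$ and $M\in L(H^{k+1},H^k)$ have norms at most $\eta$, with $KJ=-JK$. Assume that they depend on a smooth $\bfp$, bounded in $H^{r+1}$, and satisfy $(2.4)$ in these norms. Then for $y_\pm\in C^\infty_\pm$ the system
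\begin{equation}\tag{3.1}
\begin{array}{rl}
(K-Z)f+\delta\big((M-D)\phi\big)_-&=y_-,\\
(K-Z)g+\big((M-D)\phi\big)_+&=y_+,
\end{array}\qquad \phi=f+\delta g,
\end{equation}
has a unique solution $(f,g)\in C^\infty_+\times C^\infty_-$. With $y=(y_+,y_-)$ and constants independent of $\delta$,
\begin{equation}\tag{3.2}
\|f\|_{k+2j}+\|g\|_{k+2j}\leqslant C_j\big(\|y\|_{k+1+2j}+\|\bfp\|_{r+2j}\|y\|_{k+1}\big),\qquad j\geqslant0 .
\end{equation}}

\noindent{\em Proof.} Let $\Pi$ be the average over the rotations $e^{tW}$, and $\Pi^\perp=I-\Pi$. Functions in the range of $\Pi$ are even. On the range of $\Pi^\perp$ the eigenvalues of $Z+\delta D$ are $-im/2+\delta\nu_l$ with $m\neq0$. Hence $\mathcal R_\delta=(Z+\delta D)^{-1}\Pi^\perp$ satisfies
\begin{equation}\tag{3.3}
\|\mathcal R_\delta\|_{L(H^s)}+\|\delta\mathcal R_\delta\|_{L(H^s,H^{s+1})}\leqslant C .
\end{equation}

Adding $\delta$ times the second equation of (3.1) to the first gives
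$$
(Z+\delta D)\phi=K\phi+\delta M\phi-y_--\delta y_+ .
$$
Apply $\Pi^\perp$ to this, and apply both $\Pi$ and $\Pi^\perp$ to the second equation. We obtain
\begin{equation}\tag{3.4}
\begin{array}{l}
\phi=D^{-1}\Pi(Kg+M\phi-y_+)+\mathcal R_\delta(K\phi+\delta M\phi-y_--\delta y_+),\\[1mm]
g=\mathcal R_0\big(Kg+(M\phi-D\phi)_+-y_+\big).
\end{array}
\end{equation}

Conversely, let $(\phi,g)\in H^{k+1}\times H^k_-$ solve (3.4). The two lines of (3.4) give back the second equation of (3.1). The first line also gives the $\Pi^\perp$ part of the summed equation. Subtracting $\delta$ times the second equation from the even part of the latter yields
$$
Z(\phi_--\delta g)=\Pi^\perp K(\phi_--\delta g).
$$
For small $\eta$ this forces $\phi_-=\delta g$. The odd part is then the first equation of (3.1), with $f=\phi_+$. So (3.1) and (3.4) are equivalent.

Write (3.4) as $w=\mathscr Tw+w_0$ with $w=(\phi,g)$. By (3.3), every entry of $\mathscr T$ has norm $O(\eta)$ on $H^{k+1}\times H^k_-$, except the bounded entry $-\mathcal R_0(D\phi)_+$. Give the second component a small fixed weight, and then choose $\eta$ small. Then $\|\mathscr T\|\leqslant1/2$, which gives a unique solution and (3.2) for $j=0$.

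Now let $\Lambda_n=(n^2-\Delta)^j$, which commutes with $Z$, $D$, $\Pi$ and $J$. Since $\Delta$ is a sum of squares of infinitesimal rotations, $[\Delta^i,K]$ is a sum of terms $(Y^\gamma K)Y^{\gamma'}$ with $|\gamma|\geqslant1$ and $|\gamma|+|\gamma'|\leqslant2i$. The same holds for $M$. Hence, for fixed $\bfp$, the norm of $[\Lambda_n,\mathscr T]\Lambda_n^{-1}$ is $O(1/n)$. For large $n$ the Neumann series thus converges in the norm $\|\Lambda_nw\|$, and $w$ is smooth.

Finally take $n=1$, and write $|w|_i=\|\phi\|_{k+1+i}+\|g\|_{k+i}$. By (2.4) and interpolation,
$$
|[\Lambda_1,\mathscr T]w|_0\leqslant C_j\sum_{i=1}^{2j}(1+\|\bfp\|_{r+i})|w|_{2j-i}\leqslant C_j\big(|w|_{2j-1}+\|\bfp\|_{r+2j}|w|_0\big).
$$
Insert this in $(I-\mathscr T)\Lambda_1w=[\Lambda_1,\mathscr T]w+\Lambda_1w_0$ and absorb $|w|_{2j-1}$ by interpolation. This proves (3.2). $\quad\Box$

\section{Stationary drops}

We use the Nash--Moser theorem in the following form \cite[Theorems II.3.1.1 and III.1.1.1]{Ham}. Suppose that a smooth tame map between tame Fr\'echet spaces has an invertible derivative at every point of an open set, and that the family of inverses is continuous and tame. Then the map is locally invertible there, with smooth local inverses.

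The spaces $C^\infty_\pm$ are tame, being direct summands of $C^\infty(\Sp)$. Write $\rho=\xi+\delta\zeta$ with $\xi\in C^\infty_+$ and $\zeta\in C^\infty_-$, and define
$$
\mathscr G(\xi,\zeta;\eps,\delta)=\Big(F(\rho)_-,\ \Big[\int_0^1P'(\xi+t\delta\zeta)\zeta\,dt+Q(\rho)\Big]_+\Big).
$$
Since $P(\xi)$ is odd, $\delta$ times the second component equals $F(\rho)_+$. So zeros of $\mathscr G$ give zeros of $F$. By Lemmas 2.2 and 2.3, $\mathscr G$ is smooth and tame near the origin, and $\mathscr G(0,0;0,\delta)=0$.

\medskip\noindent{\bf Lemma 4.1}\ \ {\em In a neighborhood of the origin, $\partial_{(\xi,\zeta)}\mathscr G$ is invertible, and the family of inverses is continuous and tame.}

\medskip\noindent{\em Proof.} We have
$$
F'(\rho)=P'(\xi)+\delta\mathscr B,\qquad \mathscr B=Q'(\rho)+\int_0^1P''(\xi+t\delta\zeta)(\zeta,\cdot)\,dt .
$$
The operator $P'(\xi)$ exchanges even and odd functions. Hence, with $\phi=f+\delta g$,
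$$
\partial_{(\xi,\zeta)}\mathscr G\,(f,g)=\big(P'(\xi)f+\delta(\mathscr B\phi)_-,\ P'(\xi)g+(\mathscr B\phi)_+\big).
$$
This is immediate for $\delta\neq0$ and follows for $\delta=0$ by continuity.

Apply Lemma 3.1 to $b(\xi,\eps)$, and write $\Phi^*f=f\circ\Phi$. Put
$$
\tilde K=\omega^{-1}\Phi^*K(\xi,\eps)(\Phi^*)^{-1},\qquad M=D+\omega^{-1}\Phi^*\mathscr B(\Phi^*)^{-1}.
$$
Then
\begin{equation}\tag{4.1}
\Phi^*F'(\rho)(\Phi^*)^{-1}=\omega\big(\tilde K-Z+\delta(M-D)\big).
\end{equation}
Both $\Phi^*$ and multiplication by $\omega$ preserve parity. So after conjugating by $\Phi^*$ and dividing by $\omega$, the linearized equation becomes (3.1) with $\tilde K$ in place of $K$, and $\tilde KJ=-J\tilde K$.

By Section 2.3, $\tilde K$ and $M$ are equivariant analytic functions of
$$
\bfp=(\Phi,\omega,\xi\circ\Phi,\zeta\circ\Phi,\eps,\delta).
$$
They vanish at $(\id,1,0,0,0,0)$ by Lemma 2.2(2). Thus Lemmas 2.3 and 3.2 apply near the origin.

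The tuple $\bfp$ depends tamely on $(\xi,\zeta,\eps,\delta)$, and composition and inversion of diffeomorphisms are tame \cite[Section II.2]{Ham}. So (3.2) gives tame estimates for the inverse $V$ of $\mathscr L=\partial_{(\xi,\zeta)}\mathscr G$. Continuity follows from these estimates and the identity $Vy-V_0y_0=V(y-\mathscr LV_0y_0)$. $\quad\Box$

\medskip
We can now prove the first main result. Let
\begin{equation}\tag{4.2}
\rho_1=\frac{\alpha\beta'(0)}{2}\cdot\frac{\theta_1^2-\theta_2^2+2\delta\nu_2\theta_1\theta_2}{1+\delta^2\nu_2^2},
\end{equation}
where $\beta'(0)=5/2$ for $d=3$ and $\beta'(0)=2$ for $d=2$.

\medskip\noindent{\bf Theorem 4.2}\ \ {\em Let $d=2$ or $3$. There is $\lambda_0$ such that for every $\lambda\geqslant\lambda_0$ and every $\sigma\in[0,\infty)$ the problem $(1.1)$ has a smooth stationary solution $\Omega_*=\Omega_{\rho_*}$, with $\Pi_*\rho_*=0$ and $\Omega_*=-\Omega_*$. The function $\rho_*\in C^\infty(\Sp)$ depends smoothly on $(\lambda,\sigma)$ up to $\sigma=0$. For every $s$,
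\begin{equation}\tag{4.3}
\|\rho_*-\lambda^{-1}\rho_1\|_s\leqslant C_s\lambda^{-2},
\end{equation}
where $C_s$ is independent of $\lambda$ and $\sigma$.}

\medskip\noindent{\em Proof.} By Lemma 4.1, the Nash--Moser theorem applies to the map $(\xi,\zeta,\eps,\delta)\mapsto(\mathscr G,\eps,\delta)$. It gives $\eps_0,\delta_0>0$ and a locally unique zero $(\xi,\zeta)$ of $\mathscr G$, smooth in $(\eps,\delta)$ for $|\eps|\leqslant\eps_0$ and $|\delta|\leqslant\delta_0$. This zero vanishes at $\eps=0$. We set $\rho_*=\xi+\delta\zeta$.

For $\delta\geqslant\delta_0/2$, including $\delta=\infty$, we solve $\delta^{-1}P+Q=0$ instead. At $\eps=0$ this has the solution $\rho=0$, and the derivative there is the isomorphism $-(\delta^{-1}Z+D):H^{k+1}\to H^k$. The parameter $\delta^{-1}$ ranges over a compact interval. So, after decreasing $\eps_0$, the ordinary implicit function theorem gives a unique small solution $\rho_*\in H^{k+1}$.

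To see that it is smooth, solve $\delta^{-1}P^O+Q^O=0$ in the same way, with a rotation $O$ near $I$ as a further parameter. By uniqueness the solution is $\rho_*\circ O$, which is therefore a smooth $H^{k+1}$-valued function of $(O,\eps,\delta^{-1})$. Hence $\rho_*$ is a smooth function of $(\eps,\delta^{-1})$ with values in every $H^s$. For small $\eps$ the two constructions agree where they overlap, again by uniqueness.

For $\delta>0$, (2.2) gives $\Pi_*\rho_*=0$, and this persists at $\delta=0$ by continuity. Uniqueness and Lemma 2.2(4) give $\rho_*(-\theta)=\rho_*(\theta)$, and therefore $c_E=c_1=0$. So $(\rho,z)=(\rho_*,0)$ solves (2.3), and $\Omega_*$ is stationary.

Differentiating $F(\rho_*)=0$ at $\eps=0$ yields
$$
(Z+\delta D)\partial_\eps\rho_*=\beta'(0)\,\theta\cdot E\theta=\alpha\beta'(0)\theta_1\theta_2 .
$$
For $\delta>0$ the only solution is (4.2), and the case $\delta=0$ follows by continuity. Taylor's formula in $\eps$, on the compact ranges of $\delta$ and $\delta^{-1}$ used above, gives (4.3). $\quad\Box$

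\medskip\noindent{\em Remark.} The stationary drops form a smooth graph over $\Ca\in(0,\infty]$, so the branch which starts from the sphere has no turning point. At $\Ca=\infty$ we have $\rho_*=\xi$, so the limiting drop is symmetric under $J$. Since $h=\rho+O(\rho^2)$, (4.3) gives the formula stated in Section 1.

\section{Stability modulo translations}

In this section $\delta>0$, $\eps$ is small, and $L=F'(\rho_*)$ acts on the complexification of $H^k$ with domain $H^{k+1}$. Let $\langle\cdot,\cdot\rangle$ be the inner product of $H^4=H^{k+1/2}$. It is invariant under rotations, and
$$
|\langle f,g\rangle|\leqslant\|f\|_k\|g\|_{k+1},\qquad \langle Df,f\rangle\geqslant c\|f\|_{k+1}^2 .
$$
Adjoints are taken with respect to this product. If an operator is bounded on both $H^k$ and $H^{k+1}$, so is its adjoint. For a smooth field $b$, the operator $b\cdot\nabla+(b\cdot\nabla)^*$ is $(1-\Delta)^{-4}$ composed with a differential operator of order $8$, so it is bounded on every $H^s$.

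By Lemma 2.2 and (4.3),
\begin{equation}\tag{5.1}
L=-b\cdot\nabla+K-\delta D+\delta M_*,\qquad \|M_*\|_{L(H^{k+1},H^k)}\leqslant C\eps ,
\end{equation}
where $b$ is smooth.

\medskip\noindent{\bf Lemma 5.1}\ \ {\em The operator $L$ is sectorial and has compact resolvent, and its graph norm is equivalent to $\|\cdot\|_{k+1}$. If $Lf=\mu f$ with $\re\mu\geqslant0$, then $\Pi_*f=0$.}

\medskip\noindent{\em Proof.} From (5.1),
\begin{equation}\tag{5.2}
\re\langle Lf,f\rangle\leqslant C\|f\|_4^2-c\delta\|f\|_{k+1}^2 .
\end{equation}
So for $\re\mu\geqslant C$ we have $c\delta\|f\|_{k+1}\leqslant\|(\mu-L)f\|_k$. It follows that $|\mu|\|f\|_k\leqslant C_\delta\|(\mu-L)f\|_k$.

The same bounds hold along the segment from $-\delta D$ to $L$. Hence $\mu-L$ is onto, by the method of continuity. This proves the first assertions; see \cite[Proposition 2.1.11]{Lun}. The last one follows from (2.2), which gives $(\mu+Z+\delta)\Pi_*f=0$. $\quad\Box$

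\medskip
The terms of size $\eps$ in $L$ are not dissipative, but their symmetric part nearly averages out over one turn of the drop. This gives the next lemma.

\medskip\noindent{\bf Lemma 5.2}\ \ {\em There is $C_0$ such that, if $\eps$ is small and $\delta\geqslant C_0\eps^2$, then $L$ has no eigenvalue with $\re\mu\geqslant0$.}

\medskip\noindent{\em Proof.} By (4.3), uniformly in $\delta$,
$$
L=-Z-\delta D+\eps(L_1+L_2)+O(\eps^2+\eps\delta)\quad\mbox{in }L(H^{k+1},H^k),
$$
where $L_1=\partial_\eps P'(0,0)$ and $L_2=P''(0,0)(\rho_1,\cdot)$. We examine the symmetric parts of these two operators.

By Lemma 2.2(1), $L_1$ is a smooth vector field plus an operator bounded on $H^k$ and $H^{k+1}$. So $L_1+L_1^*$ is bounded on both spaces. It is linear in $E$, so it changes sign under conjugation by the rotation through $\pi/2$ in the $(x_1,x_2)$-plane.

For $\Pi_*f=0$, Lemma 2.2(3) gives
$$
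L_2f=-(\Sigma'(0)\rho_1)\theta\cdot\nabla f-(\Sigma'(0)f)\theta\cdot\nabla\rho_1 .
$$
The first term is an infinitesimal rotation of $f$, so it contributes nothing to $\re\langle L_2f,f\rangle$. In the second, $\Sigma'(0)f$ is a skew matrix which is bilinear and $O(d)$-equivariant in $(E,f)$. Write $\Pi_2f=\theta\cdot G\theta$ with $G$ symmetric and trace-free. By the Clebsch--Gordan rule and parity, $\Sigma'(0)f$ is a fixed real multiple of $[E,G]$.

Let $E^\perp$ be the image of $E$ under the rotation through $\pi/4$. By (4.2), $\rho_1=\theta\cdot(a_1E^\perp+a_2E)\theta$ with $|a_1|\leqslant C$ and $|a_2|\leqslant C\delta$. For skew $\Sigma$ and symmetric $G_1$ we have $\Sigma\theta\cdot\nabla(\theta\cdot G_1\theta)=\theta\cdot[G_1,\Sigma]\theta$. Therefore, for a real constant $c'$,
$$
2\re\langle L_2f,f\rangle=c'a_1\,\re{\rm tr}\big([E,G][E^\perp,\overline G]\big)+O(\delta)\|f\|_4^2 .
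$$
The rotation through $\pi/4$ sends $(E,E^\perp)$ to $(E^\perp,-E)$, so it changes the sign of the first term.

Combining the two observations, we have for $\Pi_*f=0$
$$
2\re\langle(L_1+L_2)f,f\rangle=\langle Sf,f\rangle+O(\delta)\|f\|_4^2 .
$$
Here $S$ is self-adjoint and is bounded on $H^k$ and $H^{k+1}$, uniformly in $\delta$. Moreover $S(t)=e^{tZ}Se^{-tZ}$ has mean zero over its period $4\pi$. Define, as a strong integral,
$$
\mathscr C=-\frac1{4\pi}\int_0^{4\pi}tS(t)\,dt .
$$
This operator is self-adjoint and has the same bounds as $S$. Integration by parts gives $[Z,\mathscr C]=-S$, and hence $2\re\langle-\mathscr CZf,f\rangle=-\langle Sf,f\rangle$.

Now let $Lf=\mu f$ with $\re\mu\geqslant0$, so that $\Pi_*f=0$. For small $\eps$ the operator $I+\eps\mathscr C$ is positive. The terms $\pm\eps\langle Sf,f\rangle$ cancel, and we get
$$
0\leqslant2\re\langle(I+\eps\mathscr C)Lf,f\rangle\leqslant(-c\delta+C\eps^2+C\eps\delta)\|f\|_{k+1}^2 .
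$$
If $\eps$ is small and $C_0$ is large, this forces $f=0$. $\quad\Box$

\medskip
In the plane the eigenvalues of $Z$ are simple, and reversibility covers the remaining range.

\medskip\noindent{\bf Lemma 5.3}\ \ {\em Let $d=2$. If $\eps$ is small and $0<\delta\leqslant C_0\eps^2$, then $L$ has no eigenvalue with $\re\mu\geqslant0$.}

\medskip\noindent{\em Proof.} We use (4.1) at $\rho_*=\xi+\delta\zeta$. On the circle, $Z\omega=0$ means that $\omega$ is constant. The norms of $\tilde K$ and $M$ are at most some $\eta$, which tends to $0$ with $\eps$. So we must exclude nonzero solutions of
\begin{equation}\tag{5.3}
(\mu+Z+\delta D)f=\tilde Kf+\delta Mf,\qquad \re\mu\geqslant0 .
\end{equation}

Let $e_j=e^{ij\varphi}$ and $\langle j\rangle=(1+j^2)^{1/2}$. Choose an integer $m$ with $|\im\mu-m/2|\leqslant1/4$, and write $f=f_me_m+f^\perp$. For $j\neq m$, the multiplier on the left of (5.3) has modulus at least $\max\{1/4,\delta\nu_{|j|}\}$. Hence
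$$
\|f^\perp\|_{k+1}\leqslant C\eta\|f\|_{k+1},\qquad \|f^\perp\|_k\leqslant4\eta\big(\|f\|_k+\delta\|f\|_{k+1}\big).
$$
By the first bound we may normalize $f_m=1$, and then $\|f\|_{k+1}\leqslant2\|e_m\|_{k+1}$. The $m$-th coefficient of (5.3) now gives $\re\mu+\delta\nu_{|m|}\leqslant C\eta(1+\delta\langle m\rangle)$. Thus $\delta\langle m\rangle\leqslant1$, and the second bound yields $\|f\|_k\leqslant2\|e_m\|_k$.

Write $f=f'+if''$, where $f'$ and $f''$ have real Fourier coefficients. Then $f''_m=0$. The operator $\tilde K$ is real and anticommutes with $J:\varphi\mapsto-\varphi$. Therefore $i\tilde K$ preserves the functions with real Fourier coefficients. Taking real parts of the coefficients in (5.3), we get
\begin{equation}\tag{5.4}
(\re\mu+\delta\nu_{|j|})f'_j+(j/2-\im\mu)f''_j=(i\tilde Kf'')_j+\delta\,\re(Mf)_j .
\end{equation}
The equations with $j\neq m$ give, after absorbing the term with $\tilde K$,
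$$
\|f''\|_k\leqslant C\big(\re\mu\,\|f\|_k+\delta\|f\|_{k+1}\big)\leqslant C(\re\mu+\delta\langle m\rangle)\|e_m\|_k .
$$
The equation with $j=m$ then gives $\re\mu+\delta\nu_{|m|}\leqslant C\eta(\re\mu+\delta\langle m\rangle)$. Since $\delta>0$, this is impossible for small $\eta$. $\quad\Box$

\medskip
These lemmas lead to the second main result. Solutions of (1.1) are understood in the form $z(t)+\Omega_{\rho(t)}$, with $z$ of class $C^1$, and with $\rho$ continuous in $H^{9/2}$ and $C^1$ in $H^{7/2}$.

\medskip\noindent{\bf Theorem 5.4}\ \ {\em There are $\lambda_0$ and $c_0>0$ with the following property. Let $\lambda\geqslant\lambda_0$, and assume that
$$
d=2,\quad 0<\Ca<\infty,\qquad\mbox{or}\qquad d=3,\quad 0<\Ca\leqslant c_0\lambda .
$$
Then there is $\nu>0$, and for every $\eta>0$ there is $\eta'>0$, such that the following assertions hold whenever $z_0\in\RR^d$, $\Pi_0\rho_0=0$ and $\|\rho_0-\rho_*\|_{9/2}\leqslant\eta'$.

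$(1)$ The problem $(1.1)$ with $\Omega(0)=z_0+\Omega_{\rho_0}$ has a unique solution for all $t\geqslant0$.

$(2)$ This solution can be written $\Omega(t)=z(t)+\Omega_{\rho(t)}$, where
$$
\|\rho(t)-\rho_*\|_{9/2}+|z'(t)-Az(t)|\leqslant\eta e^{-\nu t}.
$$

$(3)$ If $\alpha\leqslant1$, in particular for simple shear, there is a unique $z_\infty\in\RR^d$ such that $\Omega(t)-e^{tA}z_\infty$ converges exponentially to $\Omega_*$.}

\medskip\noindent{\em Proof.} Take $c_0=1/C_0$. The condition $\Ca\leqslant c_0\lambda$ is then $\delta\geqslant C_0\eps^2$. By Lemmas 5.1--5.3, $L$ is sectorial, its spectrum is discrete, and none of it lies in the closed right half plane. So its spectral bound is negative.

After moving the center slightly, as in Section 2.2, we may assume $\Pi_*\rho_0=0$. The map $F$ is analytic from $H^{k+1}$ to $H^k$, and $H^{k+1}$ is dense in $H^k$. The principle of linearized stability \cite[Theorem 9.1.2]{Lun} therefore gives a global solution of $\rho'=F(\rho)$ with
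$$
\|\rho(t)-\rho_*\|_{k+1}\leqslant Ce^{-\nu t}\|\rho_0-\rho_*\|_{k+1}.
$$
By (2.2), $\Pi_*\rho(t)=0$. The second equation of (2.3) then determines $z(t)$, and we obtain a solution of (1.1). Since $c_E$ and $c_1$ vanish at $\rho_*$, this proves (2).

Any other solution, written on the slice, also solves (2.3). As long as it stays near $\rho_*$, the difference $f$ of the two shapes satisfies $\|f'-Lf\|_k\leqslant\frac12c\delta\|f\|_{k+1}$. So (5.2) and Gronwall's inequality give $f=0$. By continuation this proves (1).

If $\alpha\leqslant1$, then $\|e^{tA}\|\leqslant C(1+|t|)$. Assertion (3) follows with $z_\infty=z(0)+\int_0^\infty e^{-tA}(z'-Az)\,dt$. This vector is unique because $e^{tA}z\to0$ only for $z=0$. $\quad\Box$

\medskip\noindent{\em Remark.} The constants $\nu$ and $\eta'$ depend on $\lambda$ and $\sigma$. For $d=3$ the eigenspaces of $Z$ are infinite dimensional, so the proof of Lemma 5.3 does not apply. The drop of Theorem 4.2 still exists for $\Ca>c_0\lambda$, but its stability in that range remains open.

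\end{document}
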